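\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[a4paper]{geometry}

\newcommand{\unmarked}[1]{{\renewcommand{\thefootnote}{}\footnotetext{#1}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\incl}{i}
\DeclareMathOperator{\supp}{supp}
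\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{A Banach space on which every operator attains its norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\unmarked{\emph{Mathematics Subject Classification (2020):} 46B03, 46B04, 46B20, 46B28}
\unmarked{\emph{Keywords:} Norm attaining operators, hereditarily indecomposable Banach spaces, renormings, compact approximation property}

\begin{abstract}
We construct, over the real and over the complex field, an infinite-dimensional Banach space $Y$ such that every bounded operator from $Y$ to $Y$ attains its norm. This answers a question of M. I. Ostrovskii. The space is uniformly convex and uniformly smooth, and the real example is hereditarily indecomposable. The main step is a renorming theorem: if a separable superreflexive space fails the compact approximation property, and all its operators are compact perturbations of scalars, then a generic equivalent norm on it has the required property. We also give a complete construction of a space satisfying these hypotheses.
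\end{abstract}

\section{Introduction}

Throughout, Banach spaces and their subspaces are infinite-dimensional, subspaces are closed, and operators are linear and bounded. We write $\cL(Y)$ for the algebra of operators on $Y$, and $\incl_{Y,X}$ for the inclusion of a subspace $Y$ into $X$. An operator $T$ \textit{attains its norm} if $\|Ty\|=\|T\|$ for some unit vector $y$.

\smallskip

A space is \textit{hereditarily indecomposable} (HI) if it contains no topological direct sum of two subspaces. Since their discovery by W. T. Gowers and B. Maurey \cite{GM}, these spaces have been the main source of spaces with few operators. V. Ferenczi \cite{Fer} built a uniformly convex one. S. A. Argyros and R. G. Haydon \cite{AH} built a nonreflexive one with the \textit{scalar-plus-compact property}: each of its operators is the sum of a multiple of the identity and a compact operator. N. de Rancourt \cite{dR} derived the basic facts on operators on HI spaces from Fredholm theory, over both fields at once, and applied a quantitative form of his argument to an isometric problem. We deal here with another isometric problem, for which spaces with few operators are the natural candidates.

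\begin{question}[Ostrovskii, see \cite{MP}]\label{q:main}
Is there a Banach space $Y$ such that every operator $Y\to Y$ attains its norm?
\end{question}

By James' theorem such a space is reflexive, and so is $\cL(Y)$, being the dual of $Y\widehat\otimes_\pi Y^*$. It follows from work of N. J. Kalton \cite{Kal74} that $Y$ is separable. J. R. Holub \cite{Hol} showed that $Y$ must fail the approximation property, and S. Dantas, M. Jung and G. Mart\'inez-Cervantes \cite{DJMC} extended this to the bounded compact approximation property. The question is recorded as open in the recent paper \cite[Problem A]{DJM}. Our purpose is to answer it.

\begin{thm}\label{thm:main}
Over $\R$ and over $\C$, there is a separable, uniformly convex and uniformly smooth Banach space $Y$ such that every operator $Y\to Y$ attains its norm. In the real case, $Y$ can be taken HI.
\end{thm}

Having few operators does not settle the matter by itself. Suppose that $T=\lambda\Id+K$ with $K$ compact, and that $(x+u_n)$ is a maximizing sequence for $T$, with $(u_n)$ weakly null. Then $T(x+u_n)=Tx+\lambda u_n+o(1)$, and one has to show that nothing is gained by keeping the terms $u_n$. In Hilbert space this can be done as soon as $\|T\|>|\lambda|$ (see \cite{Kov}), because $\limsup\|x+u_n\|$ depends on $x$ only through $\|x\|$. This is Kalton's property (M). But a separable space with property (M) contains $c_0$ or some $\ell_p$ \cite{Kal93}, so no HI space has it. We use the failure of approximation instead, and prove the following.

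\begin{thm}\label{thm:generic}
Let $Y$ be a real or complex separable superreflexive space which has the scalar-plus-compact property and fails the compact approximation property. Then, for a residual set of equivalent norms on $Y$, every operator on $Y$ attains its norm.
\end{thm}

We know of no published example satisfying these hypotheses, so we construct one. By a theorem of A. Szankowski, it can be found inside the following space when $p\neq2$.

\begin{thm}\label{thm:space}
Let $1<p<\infty$. There is a real superreflexive space $X$ with a basis, containing the spaces $\ell_p^n$ uniformly, such that for every subspace $Y$ of $X$, every operator $Y\to X$ has the form $\lambda\incl_{Y,X}+K$ with $K$ compact.
\end{thm}

Theorem \ref{thm:generic} is proved in section \ref{sec:generic}. The next three sections do not depend on it and contain the proof of Theorem \ref{thm:space}. Section \ref{sec:colours} adapts the solution of the distortion problem by E. Odell and Th. Schlumprecht \cite{OS}, section \ref{sec:space} defines $X$, and section \ref{sec:operators} determines its operators and ends with the proof of Theorem \ref{thm:main}. The classical results that we rely on are gathered in section \ref{sec:background}.

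\section{Superreflexivity and compact approximation}\label{sec:background}

We shall recognize superreflexive spaces by a criterion of R. C. James \cite{Jam}.

\begin{thm}[James]\label{thm:James}
A space fails to be superreflexive if and only if there is $\eps>0$ such that, for every $n$, its unit ball contains vectors $x_1,\dots,x_n$ with
\[\dist(\conv\{x_1,\dots,x_i\},\conv\{x_{i+1},\dots,x_n\})\geq\eps\qquad(1\leq i<n).\]
\end{thm}

Let $\cN(Y)$ be the set of equivalent norms on $Y$, with the complete metric given by $\sup_{y\neq0}|\log(N(y)/N'(y))|$. For $N\in\cN(Y)$, the associated operator norm is also denoted by $N$. The next statement combines P. Enflo's renorming theorem \cite{Enf} with the category argument of \cite{FZZ}.

\begin{thm}\label{thm:Enflo}
If $Y$ is superreflexive, the norms that are both uniformly convex and uniformly smooth form a residual subset of $\cN(Y)$.
\end{thm}

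Indeed, uniform convexity is a $G_\delta$ condition, and if $N_0$ is uniformly convex, then so is $(N^2+\eps N_0^2)^{1/2}$ for all $N\in\cN(Y)$ and $\eps>0$. The same applies to the dual norms.

\smallskip

A space has the \textit{compact approximation property} (CAP) if its identity can be approximated by compact operators, uniformly on each compact set. For the next result, see \cite{Sza} and \cite[section 1.g]{LT}.

\begin{thm}[Szankowski]\label{thm:Szankowski}
A real space containing the spaces $\ell_p^n$ uniformly, for some $p\neq2$, has a subspace without the CAP.
\end{thm}

We also need an elementary fact.

\begin{lem}\label{lem:biorth}
Let $(v_k)$ be a normalized weakly null sequence in a reflexive space. After passing to a subsequence, there are functionals $w_k$, tending weakly to $0$, such that $\|w_k\|\leq3$, $w_k(v_k)=1$, and $|w_k(v_l)|\leq1/\max(k,l)$ for $k\neq l$.
\end{lem}

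\begin{proof}
Take norming functionals $w_k'$ for the $v_k$. We may assume that they converge weakly to some $w$. Put $w_k=(w_k'-w)/(1-w(v_k))$ for large $k$, and pass to a sparse enough subsequence.
\end{proof}

\section{Generic norms}\label{sec:generic}

In this section $Y$ is a space over $\K=\R$ or $\C$ satisfying the hypotheses of Theorem \ref{thm:generic}. Each $T\in\cL(Y)$ is uniquely written $T=\lambda(T)\Id+K_T$ with $K_T$ compact. The functional $\lambda$ is linear and multiplicative. Testing $T$ on a normalized weakly null sequence shows that $|\lambda(T)|\leq N(T)$ for all $N\in\cN(Y)$.

\smallskip

In the first two lemmas, $\|\cdot\|$ is any equivalent norm. Let $\cB$ be the unit ball of $\cL(Y)$ with the weak operator topology. It is compact and metrizable, since $Y$ is separable and reflexive. The failure of the CAP is used only through the following lemma.

\begin{lem}\label{lem:continuity}
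The functional $\lambda$ is continuous on $\cB$.
\end{lem}

\begin{proof}
Otherwise there is a sequence $T_n\to T$ in $\cB$ with $\lambda(T_n)\to\mu\neq\lambda(T)$. The compact operators $(K_{T_n}-K_T)/(\lambda(T)-\mu)$ are uniformly bounded and tend to $\Id$ in the weak operator topology. So $\Id$ lies in the strong closure of their convex hull. On bounded sets of operators, strong convergence implies uniform convergence on compact sets. Hence $Y$ has the CAP, a contradiction.
\end{proof}

\begin{lem}\label{lem:fixed}
If $|\lambda(T)|=\|T\|$, then $T$ attains its norm.
\end{lem}

\begin{proof}
We may assume that $\lambda(T)=\|T\|=1$. Let $P$ be a cluster point in $\cB$ of the averages $A_n=(T+\dots+T^n)/n$. Since $\|TA_n-A_n\|\to0$, we have $TP=P$. Since $\lambda(A_n)=1$, Lemma \ref{lem:continuity} gives $P\neq0$. So $T$ fixes a unit vector.
\end{proof}

For the remaining operators, we shall force maximizing sequences to be relatively compact.

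\begin{defin}
Let $0<\delta<1$. A norm $N\in\cN(Y)$ is \textit{$\delta$-good} if there is $\eps>0$ such that, for every $T\neq0$ with $|\lambda(T)|\leq(1-\delta)N(T)$, the set
\[\{y\in Y: N(y)\leq1,\ N(Ty)>(1-\eps)N(T)\}\]
is covered by finitely many $N$-balls of radius $\delta$.
\end{defin}

\begin{prop}\label{prop:dense}
Let $0<\delta\leq1/20$. Every uniformly convex and uniformly smooth norm in $\cN(Y)$ is a limit of $6\delta$-good norms.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:generic} from Proposition \ref{prop:dense}]
In the definition above, $\eps$ does not depend on $T$. Hence all norms close enough to a $6\delta$-good norm are $12\delta$-good, with $\eps/2$ in place of $\eps$. By Theorem \ref{thm:Enflo} and Proposition \ref{prop:dense}, the set of $12\delta$-good norms has dense interior. So the norms that are $\delta$-good for arbitrarily small $\delta$ form a residual set.

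Let $N$ be such a norm and $T\in\cL(Y)$. If $|\lambda(T)|=N(T)$, Lemma \ref{lem:fixed} applies. Otherwise every maximizing sequence for $T$ is totally bounded, and $T$ attains its norm at any cluster point of such a sequence.
\end{proof}

We turn to Proposition \ref{prop:dense}. The new unit ball will be obtained from the old one by adding points and cutting off slices, two operations familiar from \cite{Scha,Par}. They will be arranged so that every separated sequence that almost norms an operator is beaten, by a fixed margin, by one of the added points.

\smallskip

Fix $\delta$ and a uniformly convex and uniformly smooth norm $\|\cdot\|$, with unit ball $B$ and dual unit ball $B^*$. Fix a nondecreasing function $\omega$ with $0<\omega(\eps)\leq\eps$ such that, in $B$ as well as in $B^*$,
\[\|z-z'\|\geq\eps\quad\Longrightarrow\quad\|(z+z')/2\|\leq1-\omega(\eps).\]
We work with triples $\xi=(x,f,t)\in B\times B^*\times\K$. \textit{Convergence} of triples, like all topological notions, refers to the weak topologies on $B$ and $B^*$, which are compact and metrizable. \textit{Distances} and \textit{diameters} refer to the norm $\max(\|x\|,\|f\|,|t|)$. Let $G$ be the closure of $\{(z,z^*,z^*(z)):z\in B,\ z^*\in B^*\}$; it is compact. For $T\in\cL(Y)$, put
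\[\widehat T(x,f,t)=f(K_Tx)+\lambda(T)t.\]
As $K_T$ is compact, $\widehat T$ is continuous. Moreover $\widehat T(z,z^*,z^*(z))=z^*(Tz)$. Finally, let
\[\kappa=\min\{\omega(\delta^2/3),\ \omega(\omega(\delta)/3)\},\qquad A=\{(x,f,t)\in G:\|x\|,\|f\|,|t|\leq1-\kappa\}.\]
The set $A$ is compact, and $\kappa\leq\omega(\delta)/3\leq\delta$.

\begin{lem}\label{lem:inA}
Suppose that $\|T\|=1$ and $|\lambda(T)|\leq1-\delta$. Let $(z_n)$ be a $\delta$-separated sequence in $B$, let $z_n^*\in B^*$, and suppose that $(z_n,z_n^*,z_n^*(z_n))\to\xi$. If $|\widehat T(\xi)|\geq1-\kappa$, then $\xi\in A$.
\end{lem}

\begin{proof}
Write $\xi=(x,f,t)$. Since $x$ is the weak limit of $(z_n+z_{n+1})/2$, we have $\|x\|\leq1-\omega(\delta)$. From $\widehat T(\xi)=f(Tx)+\lambda(T)(t-f(x))$ we get $|t-f(x)|\geq2\omega(\delta)/3$. Now $t-f(x)=\lim(z_n^*-f)(z_n)$, so $\|z_n^*-f\|\geq\omega(\delta)/3$ for large $n$. As $f$ is the weak limit of $(z_n^*+f)/2$, it follows that $\|f\|\leq1-\kappa$.

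Choose a scalar $\zeta$ of modulus $1$ with $|\widehat T(\xi)+\zeta t|=|\widehat T(\xi)|+|t|$. Since $K_T$ is compact and $|\lambda(T)-\zeta|\geq\delta$, we have $\liminf\|(T-\zeta\Id)(z_n-z_{n+1})\|\geq\delta^2$. So $\|Tz_n-\zeta z_n\|\geq\delta^2/3$ for infinitely many $n$, and for these $n$ we have $|z_n^*(Tz_n+\zeta z_n)|\leq2-2\kappa$. Therefore $|\widehat T(\xi)|+|t|\leq2-2\kappa$, and $|t|\leq1-\kappa$.
\end{proof}

Let $0<m\leq\kappa/100$ be arbitrary; the new norm will be within $4m$ of $\|\cdot\|$. Put
\[a=m/100,\qquad r=a^2\kappa/8,\]
fix an integer $L>8/(r\,\omega(r/2))$, and let $\eta=m/(30L)$. Define the \textit{rank} and the \textit{weight} of $\xi=(x,f,t)\in A$ by
\[\rk\xi=\left\lceil L(\|x\|+\|f\|)/2\right\rceil\in\{0,\dots,L\},\qquad\beta(\xi)=e^{(3-\rk\xi/L)m}\in[e^{2m},e^{3m}].\]
The next lemma is a form of the finiteness of the Szlenk derivation \cite{Szl} in uniformly convex spaces.

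\begin{lem}\label{lem:cells}
The set $A$ can be partitioned into countably many nonempty sets, called cells, of diameter at most $r$ and on each of which the rank is constant, with the following property. If $\xi_n\to\xi$ and the $\xi_n$ lie in pairwise distinct cells of rank $l$, then $\rk\xi<l$.
\end{lem}

\begin{proof}
Let $A_l$ be the set of triples of rank $l$. Suppose that $(x_n,f_n,t_n)\to(x,f,t)$ within $A_l$. Since $\liminf\|f_n\|\geq\|f\|$, the number $R=\limsup\|x_n\|$ is at most $\|x\|+2/L$. If $\|x_n-x\|\geq r/2$ infinitely often, then $R\geq r/4$, and uniform convexity applied to $(x_n+x)/2$ gives $\|x\|\leq R(1-\omega(r/2))$. This contradicts the choice of $L$. The same argument applies to $(f_n)$. Thus every point of $A_l$ has a neighbourhood in $A_l$ of diameter at most $r$.

Being separable and metrizable, $A_l$ has a countable, locally finite cover by sets of diameter at most $r$. Making these sets disjoint, we get the cells of rank $l$. In the situation of the statement, $\rk\xi\leq l$ by weak lower semicontinuity of the norms, and $\xi\notin A_l$ by local finiteness.
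\end{proof}

Choose a point $\xi_D$ in each cell $D$. We now replace it by \emph{finitely many} pairs in $B\times B^*$. This is the second use of Lemma \ref{lem:continuity}.

\begin{lem}\label{lem:base}
There is a finite or infinite sequence of pairs $(z_i,z_i^*)\in B\times B^*$ and of cells $D_i$, in which each cell occurs finitely many times, with the following properties. Write $\xi_{D_i}=(x_i,f_i,t_i)$, $u_i=z_i-x_i$ and $g_i=z_i^*-f_i$.
\begin{enumerate}[\upshape(i)]
\item If the sequence is infinite, then $(u_i)$ and $(g_i)$ are weakly null.
\item The numbers $|z_i^*(z_i)-t_i|$, and $|z_h^*(u_i)|$, $|g_i(z_h)|$ for $h<i$, are at most $r/i$.
\item For every cell $D$ and every $(T,y,y^*)\in\cB\times2B\times2B^*$, there is $i$ with $D_i=D$ and
\[|g_i(K_Tu_i)|+|g_i(y)|+|y^*(u_i)|<\eta.\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix metrics for the weak topologies of $2B$ and $2B^*$, and treat the cells one after the other. Suppose that $i_0$ pairs have been chosen and that $D$ is the next cell. Since $\xi_D\in G$, we can successively choose pairs $(z_i,z_i^*)$ for all $i>i_0$, with $D_i=D$, so that (ii) holds and $u_i,g_i$ are within $1/i$ of $0$ for the chosen metrics.

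By Lemma \ref{lem:continuity}, the inequality in (iii) defines, for each $i>i_0$, an open subset of the compact space $\cB\times2B\times2B^*$. These sets cover it, because each $K_T$ is compact. So there is $i_1>i_0$ such that those with $i\leq i_1$ cover it. Discard the pairs with $i>i_1$ and go on to the next cell.
\end{proof}

By (ii) and the definition of $A$, we have
\begin{equation}\label{eq:separation}
|z_h^*(z_i)|\leq1-\kappa+r\qquad\text{for all }h,i.
\end{equation}

Next we perturb $(z_i,z_i^*)$ in countably many ways, so as to reproduce all the triples of $D_i$. Choose triples $\xi_{i,n}=(x_{i,n},f_{i,n},t_{i,n})\in D_i$, $n\in\N$, such that each point of $D_i$ is the limit in norm of a subsequence. Put
\[p_{i,n}=x_{i,n}+u_i,\qquad p_{i,n}^*=f_{i,n}+(1-a^2)g_i,\qquad b_{i,n}=\frac{t_{i,n}-p_{i,n}^*(p_{i,n})}{a}.\]
Then
\begin{equation}\label{eq:p}
\|p_{i,n}-z_i\|\leq r,\qquad\|p_{i,n}^*-(1-a^2)z_i^*-a^2f_i\|\leq r.
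\end{equation}
It follows that $|p_{i,n}^*(p_{i,n})-z_i^*(z_i)|\leq3r+2a^2$. Since also $|t_{i,n}-z_i^*(z_i)|\leq2r$, we get $|b_{i,n}|\leq3a$.

Take sequences $(v_k)$ in $Y$ and $(w_k)$ in $Y^*$ as in Lemma \ref{lem:biorth}. Choose pairwise distinct integers $k(i,n)\geq i+n$, and write $v_{i,n}$, $w_{i,n}$ for $v_{k(i,n)}$, $w_{k(i,n)}$. We take $k(i,n)$ so large that the values of $z_i^*$, $f_i$, $p_{i,n}^*$ at $v_{i,n}$, and the values of $w_{i,n}$ at $z_i$, $p_{i,n}$, all have modulus at most $1/(i+n)$. Put
\[y_{i,n}=p_{i,n}+av_{i,n},\qquad y_{i,n}^*=p_{i,n}^*+b_{i,n}w_{i,n}.\]
These satisfy
\begin{equation}\label{eq:y}
\|y_{i,n}-z_i\|\leq\frac m{10},\qquad\|y_{i,n}^*-z_i^*\|\leq\frac m{10},\qquad|y_{i,n}^*(y_{i,n})-t_{i,n}|\leq\frac1{i+n}.
\end{equation}

We can now define the new norm. Let $\beta_i$ be the value of $\beta$ on $D_i$, let $\cS$ be the set of all $\beta_iy_{i,n}$, and let $\cS^*$ be the set of all $\beta_iy_{i,n}^*$. These vectors and functionals are within $4m$ of $z_i$ and $z_i^*$ respectively. So \eqref{eq:separation} gives $|s^*(s)|\leq1-\kappa+r+9m\leq1$ for $s\in\cS$ and $s^*\in\cS^*$. Let $N$ be the norm whose unit ball is the closed absolutely convex hull of
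\[\Sigma=\cS\cup\{z\in B:|s^*(z)|\leq1\text{ for all }s^*\in\cS^*\}.\]
Then $e^{-4m}\|\cdot\|\leq N\leq e^{4m}\|\cdot\|$, and for all $y\in Y$,
\begin{equation}\label{eq:N}
\sup_{s^*\in\cS^*}|s^*(y)|\leq N(y)\leq\sup_{s^*\in B^*\cup\cS^*}|s^*(y)|.
\end{equation}

\begin{lem}\label{lem:lower}
If $\|T\|=1$ and $\xi\in A$, then $\beta(\xi)^2|\widehat T(\xi)|\leq N(T)+2\eta$.
\end{lem}

\begin{proof}
Let $\xi=(x,f,t)$ lie in the cell $D$, and let $i$ be given by Lemma \ref{lem:base}(iii) for $(T,K_Tx,K_T^*f)$. Let $n\to\infty$ along a subsequence on which $\xi_{i,n}\to\xi$. Then $y_{i,n}\to x+u_i$ and $y_{i,n}^*\to f+(1-a^2)g_i$ weakly, and $y_{i,n}^*(y_{i,n})\to t$. Hence
\[y_{i,n}^*(Ty_{i,n})\longrightarrow(f+(1-a^2)g_i)(K_T(x+u_i))+\lambda(T)t,\]
which is within $\eta$ of $\widehat T(\xi)$. By \eqref{eq:N}, $\beta(\xi)^2|y_{i,n}^*(Ty_{i,n})|\leq N(T)$. As $\beta(\xi)^2\leq2$, the lemma follows.
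\end{proof}

\begin{lem}\label{lem:upper}
If $\|T\|=1$ and $|\lambda(T)|\leq1-\delta$, then the set
\[M_T=\{s\in\Sigma:N(Ts)>N(T)-\eta\}\]
contains no infinite sequence that is $2\delta$-separated for $\|\cdot\|$.
\end{lem}

\begin{proof}
Suppose that $(s_\nu)$ is such a sequence; we pass to subsequences freely. By \eqref{eq:N} there are $s_\nu^*\in B^*\cup\cS^*$ such that
\[\Theta:=\lim|s_\nu^*(Ts_\nu)|\geq N(T)-\eta.\]
We shall find $\xi'\in A$ with
\begin{equation}\label{eq:goal}
\Theta\leq e^{-m/(2L)}\beta(\xi')^2|\widehat T(\xi')|.
\end{equation}
Lemma \ref{lem:lower} then gives $(1-e^{-m/(2L)})N(T)\leq3\eta=m/(10L)$. This is absurd, as the left-hand side is at least $m/(8L)$.

\smallskip

Put $\bar s_\nu=s_\nu$ if $s_\nu\in B$. Otherwise write $s_\nu=\beta_iy_{i,n}$ and put $\bar s_\nu=z_i$. Define $\bar s_\nu^*\in B^*$ in the same way. The sequence $(\bar s_\nu)$ is $\delta$-separated. We may assume that $(\bar s_\nu,\bar s_\nu^*,\bar s_\nu^*(\bar s_\nu))$ converges to some $\xi$, and then
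\[V:=|\widehat T(\xi)|=\lim|\bar s_\nu^*(T\bar s_\nu)|\geq\Theta-9m\geq1-18m\geq1-\kappa/2.\]
By Lemma \ref{lem:inA}, $\xi\in A$.

Suppose first that all the $s_\nu$ lie in $B$, or that all the $s_\nu^*$ lie in $B^*$. By \eqref{eq:y}, $\Theta\leq e^{3m}(V+m/10)\leq e^{3m+m/5}V$. Since $\beta(\xi)^2\geq e^{4m}$, \eqref{eq:goal} holds with $\xi'=\xi$.

So we may assume that $s_\nu=\beta_iy_{i,n}$ and $s_\nu^*=\beta_hy_{h,n'}^*$, with $\bar s_\nu=z_i$ and $\bar s_\nu^*=z_h^*$, where $i,n,h,n'$ depend on $\nu$. Since $(\bar s_\nu)$ is separated, $i\to\infty$. If $h<i$ for all $\nu$, then by Lemma \ref{lem:base},
\[|z_h^*(Tz_i)|\leq\|x_i\|+|z_h^*(u_i)|+\|K_Tu_i\|\leq1-\kappa+o(1).\]
If $h>i$ for all $\nu$, then likewise
\[|z_h^*(Tz_i)|\leq\|f_h\|+|g_h(z_i)|+\|K_T^*g_h\|\leq1-\kappa+o(1).\]
Both contradict $V\geq1-\kappa/2$, so we may assume that $h=i$ for all $\nu$.

Each cell occurs finitely many times among the $D_i$. We may therefore assume that the cells corresponding to different $\nu$ are distinct and have the same rank. Let $\beta_0$ be their common weight. By Lemma \ref{lem:cells}, every limit $\xi'$ of a sequence of triples, one from each of these cells, satisfies
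\begin{equation}\label{eq:drop}
\beta_0^2\leq e^{-2m/L}\beta(\xi')^2.
\end{equation}
Two cases remain.

\smallskip

\textit{Case 1: $n=n'$ for all $\nu$.} We may assume that $\xi_{i,n}\to\xi'\in A$. The differences $y_{i,n}-x_{i,n}$ and $y_{i,n}^*-f_{i,n}$ tend weakly to $0$, and $y_{i,n}^*(y_{i,n})-t_{i,n}\to0$. So $\Theta=\beta_0^2|\widehat T(\xi')|$, and \eqref{eq:drop} gives \eqref{eq:goal}.

\smallskip

\textit{Case 2: $n\neq n'$ for all $\nu$.} By \eqref{eq:p}, $y_{i,n'}^*(Ty_{i,n})$ is within $4r$ of
\[\big((1-a^2)z_i^*+a^2f_i+b_{i,n'}w_{i,n'}\big)\big(T(z_i+av_{i,n})\big).\]
In the expansion of this expression, all terms involving $v_{i,n}$ or $w_{i,n'}$ tend to $0$. This follows from the choice of the integers $k(i,n)$, the compactness of $K_T$, and the inequality $|w_{i,n'}(v_{i,n})|\leq1/i$. Since $\|f_i\|\leq1-\kappa\leq V-\kappa/2$, we obtain
\[\Theta\leq\beta_0^2\big(V-a^2\kappa/2+4r\big)=\beta_0^2|\widehat T(\xi)|.\]
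By Lemma \ref{lem:base}(i) and (ii), $\xi_{D_i}\to\xi$. So \eqref{eq:drop} applies to $\xi'=\xi$, and gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
As $m$ is arbitrarily small, it suffices to show that $N$ is $6\delta$-good. We take $\eps=\delta\eta/2$. Let $T\neq0$ satisfy $|\lambda(T)|\leq(1-6\delta)N(T)$, and normalize it by $\|T\|=1$. Then $N(T)\leq e^{8m}\leq2$ and $|\lambda(T)|\leq1-\delta$. By Lemma \ref{lem:upper}, $M_T\subseteq F+2\delta B$ for some finite set $F$. Let $Q$ be the absolutely convex hull of $F$, which is compact.

Suppose that $N(y)\leq1$ and $N(Ty)>(1-\eps)N(T)$, so that $N(Ty)>N(T)-\delta\eta$. Then $y$ is a limit of absolutely convex combinations $\sum\alpha_ks_k$ of elements of $\Sigma$ that satisfy the same strict inequality. For such a combination,
\[N(T)-\delta\eta<\sum|\alpha_k|N(Ts_k)\leq N(T)-\eta\sum_{s_k\notin M_T}|\alpha_k|,\]
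so the last sum is less than $\delta$. Since $\Sigma\subseteq2B$, the combination lies in the closed set $Q+4\delta B$, and so does $y$. This set is covered by finitely many $N$-balls of radius $6\delta$.
\end{proof}

\section{Almost disjoint sets of distributions}\label{sec:colours}

We begin the proof of Theorem \ref{thm:space}; the notation of section \ref{sec:generic} is no longer in force. Scalars are now real, $1<p<\infty$ is fixed, and $q$ is the conjugate exponent. This section follows the method of \cite{OS}. We include the proofs because we need the sets $C_j$ below to be reached by two successive averages with equal coefficients.

\smallskip

A \textit{distribution} is a finitely supported function $h\colon\N\to[0,1]$ with sum $1$. For subsets of $\N=\{1,2,\dots\}$, $E<F$ means $\max E<\min F$. A \textit{block sequence} is a sequence whose supports increase in this sense. A nonempty set $F$ is \textit{admissible} if $|F|\leq\min F$. Given distributions $h_n$, we write $h_F=|F|^{-1}\sum_{n\in F}h_n$. For two distributions, put
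\[[g,h]=\sum_kg(k)^{1/q}h(k)^{1/p}.\]
H\"older's inequality on $\{g\leq h\}$ and on its complement gives the second of the inequalities
\begin{equation}\label{eq:overlap}
\|g\wedge h\|_1\leq[g,h]\leq\|g\wedge h\|_1^{1/p}+\|g\wedge h\|_1^{1/q}.
\end{equation}
Fix integers $2\leq m_1<m_2<\cdots$, and then integers $1=n_0<n_1<\cdots$, such that
\[(5m_j^{-1/2})^{1/p}+(5m_j^{-1/2})^{1/q}\leq j^{-2},\qquad n_j\geq m_j(3n_{j-1})^{m_j+1},\qquad66\,n_j^{-1/p}\leq4^{-j}.\]

\begin{prop}\label{prop:colours}
There are sets of distributions $C_1,C_2,\dots$ such that:
\begin{enumerate}[\upshape(i)]
\item if $i\neq j$, $g\in C_i$ and $h\in C_j$, then $[g,h]\leq\min(i,j)^{-2}$;
\item for every block sequence $(h_n)$ of distributions, there are admissible sets $F_1<F_2<\cdots$ with $|F_k|\to\infty$ such that, for every $j$, the average of any $n_j$ of the distributions $h_{F_k}$ belongs to $C_j$.
\end{enumerate}
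\end{prop}

We use an auxiliary mixed Tsirelson norm on $c_{00}$ (see \cite{Schl,AD}). It is $1$-unconditional, is dominated by $\|\cdot\|_1$, and satisfies
\[\tn{u}=\max\Big\{\|u\|_\infty,\ \sup_{j\geq1}\frac{\tn{u}_{n_j}}{m_j}\Big\},\qquad\text{where }\tn{u}_M=\sup\sum_i\tn{E_iu}.\]
The last supremum is over families of at most $M$ disjoint intervals, and $Eu$ is the restriction of $u$ to $E$. Let $\tn{\cdot}^*$ be the dual norm.

\begin{lem}\label{lem:entropy}
Let $(h_n)$ be a block sequence of distributions, $M\geq2$ an integer, and $\gamma>0$. There are an admissible set $F$ with $|F|\geq M$ and vectors $u,v\geq0$ supported in $\supp h_F$ such that
\[\tn{u}\leq1,\qquad\tn{u}_M\leq2,\qquad\tn{v}^*\leq1,\qquad\|h_F-uv\|_1\leq2\sqrt\gamma.\]
\end{lem}

\begin{proof}
For a finite nonempty set $F$, let $\Ent(F)$ be the maximum of $\sum_kh_F(k)\log u(k)$ over $u\geq0$ with $\tn{u}\leq1$. It is attained at a vector $u^F$ with the same support as $h_F$. Let $v^F=h_F/u^F$ on this support, and $v^F=0$ elsewhere. Differentiating along segments issued from $u^F$ gives $\tn{v^F}^*\leq1$.

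Since $\log m_j/\log n_j\to0$, there are $j$ and $R\geq1$ with $M^R\leq n_j$ and $\log m_j\leq\gamma R$. Let $I=(M^R,2M^R]$. For $n\in I$, let $\alpha_n$ be the norm of the restriction of $u^I$ to $\supp h_n$. Then $\sum\alpha_n\leq m_j$, so by concavity of the logarithm,
\[\Ent(I)\leq M^{-R}\sum_{n\in I}\big(\Ent(\{n\})+\log\alpha_n\big)\leq M^{-R}\sum_{n\in I}\Ent(\{n\})-R\log M+\gamma R.\]
Divide $I$ into $M$ equal intervals, divide each of them in the same way, and so on, $R$ times. By telescoping, one of the intervals $F$ that are divided in this process, with parts $F^1,\dots,F^M$, satisfies
\[\Ent(F)\leq\frac1M\sum_{i=1}^M\Ent(F^i)-\log M+\gamma.\]
Put $u=M^{-1}\sum_iu^{F^i}$ and $v=v^F$. Clearly $\tn{u}\leq1$. Given $M$ disjoint intervals, there are at most $2M$ pairs formed by one of them and one of the vectors $u^{F^i}$ whose support it meets. So $\tn{u}_M\leq2$.

Write $uv=\rho h_F$, where $\rho=u/u^F$ on $\supp h_F$. We have $\sum h_F\rho\leq1$ and $\sum h_F\log\rho\geq-\gamma$. By Jensen's inequality $\sum h_F\sqrt\rho\geq e^{-\gamma/2}$, whence $\sum h_F(1-\sqrt\rho)^2\leq\gamma$. Since $\sum h_F(1+\sqrt\rho)^2\leq4$, the Cauchy--Schwarz inequality gives $\sum h_F|1-\rho|\leq2\sqrt\gamma$.
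\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:colours}]
Let $C_j$ be the set of distributions $h$ for which there are $u,v\geq0$ in $c_{00}$ with
\[\|h-3uv\|_1\leq\frac1{m_j},\qquad\tn{u}_{n_{j-1}}\leq1,\qquad\ip vw\leq\frac{\tn{w}_{n_j}}{m_j}\quad(w\in c_{00}).\]
Let $i<j$, and let $h\in C_i$ and $h'\in C_j$ have witnesses $(u,v)$ and $(u',v')$. Then
\[\|uv\wedge u'v'\|_1\leq\sum\sqrt{uvu'v'}\leq\ip v{u'}^{1/2}\ip{v'}u^{1/2}\leq m_i^{-1/2}.\]
So $\|h\wedge h'\|_1\leq5m_i^{-1/2}$, and (i) follows from \eqref{eq:overlap}.

\smallskip

For (ii), apply Lemma \ref{lem:entropy} repeatedly, with integers $M_1<M_2<\cdots$, to get $F_k,u_k,v_k$ with $\|h_{F_k}-u_kv_k\|_1\leq2^{-k}$. We take $M_k>\max F_{k-1}$, and so large that $n_i>M_k$ implies $m_i\geq\|u_1+\dots+u_{k-1}\|_1$. For a finite set $H$, put $u_H=\sum_{k\in H}u_k$. For every $i$,
\begin{equation}\label{eq:RIS}
\tn{u_H}_{n_i}/m_i\leq2|H|/m_i+2.
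\end{equation}
Indeed, each $u_k$ with $M_k\geq n_i$ contributes at most $2/m_i$. The last $u_k$ with $M_k<n_i$ contributes at most $1$, and so does the sum of all earlier ones.

Fix $j$. If an estimate $\tn{u_H}\leq\alpha|H|+b$, with $b\geq1$, holds for all $H$, then
\begin{equation}\label{eq:split}
\tn{u_H}_{n_{j-1}}\leq\alpha|H|+n_{j-1}(b+2)\leq\alpha|H|+3n_{j-1}b,
\end{equation}
because an interval cuts at most two of the $u_k$. It follows by induction on $s\geq0$ that
\[\tn{u_H}\leq\max(2/m_j,2^{-s})|H|+(3n_{j-1})^s\qquad\text{for all }H;\]
in the inductive step one uses the equation of the norm, with \eqref{eq:RIS} for the indices $i\geq j$, and with \eqref{eq:split} and $m_i\geq2$ for the indices $i<j$. Take $s=m_j$ and apply \eqref{eq:split} once more. For $|H|=n_j$, this gives $\tn{u_H}_{n_{j-1}}\leq3n_j/m_j$. Hence $u=m_ju_H/(3n_j)$ and $v=m_j^{-1}\sum_{k\in H}v_k$ witness that $n_j^{-1}\sum_{k\in H}h_{F_k}\in C_j$.
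\end{proof}

For a distribution $h$, put $\alpha_j(h)=\sup_{g\in C_j}[g,h]$.

\begin{lem}\label{lem:few}
For each $\eps>0$, the number of indices $j$ with $\alpha_j(h)>\eps$ is bounded independently of $h$.
\end{lem}

\begin{proof}
Choose $M$ with $M^{-1/p}+M^{-1/q}\leq\eps$. If there are $2M$ such indices, select $M$ of them that are at least $M$, with $g_j\in C_j$ such that $[g_j,h]>\eps$. Partition $\N$ into sets $B_j$ such that $g_j$ is the largest of the selected distributions on $B_j$. By \eqref{eq:overlap} and Proposition \ref{prop:colours}(i), the mass of $g_j$ outside $B_j$ is at most $\sum_{i\neq j}\|g_i\wedge g_j\|_1\leq1/M$. For some $j$, the mass of $h$ on $B_j$ is at most $1/M$. For this $j$, H\"older's inequality gives $[g_j,h]\leq\eps$, a contradiction.
\end{proof}

\section{A superreflexive space}\label{sec:space}

Our space combines a relative of the convexified Tsirelson space \cite{FJ} with the coding method of \cite{MR,GM}. HI spaces built on Tsirelson's space, by a different mechanism, appear in \cite{AM}. Here each norming functional is represented by an array, whose rows record how many times the Tsirelson operation has been applied.

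\smallskip

An \textit{array} is a finitely supported real function $\varphi$ on $\N\times\{0,1,2,\dots\}$. Its \textit{support} is the set of $k\in\N$ such that $\varphi(k,\cdot)\neq0$. For an interval $E$, $E\varphi$ is its restriction to $E\times\{0,1,2,\dots\}$. Arrays carry the usual $\ell_s$-norms and the usual pairing $\ip\cdot\cdot$. Let $S$ be the shift by two rows: $(S\varphi)(k,r+2)=\varphi(k,r)$, and $S\varphi$ vanishes on rows $0$ and $1$. An array acts on $x\in c_{00}$ by
\[\varphi[x]=\sum_{k,r}4^{-r}\varphi(k,2r)\,x(k),\]
so that $(S\varphi)[x]=\varphi[x]/4$. Let $\delta_k$ and $\tau_k$ be the indicator functions of $(k,0)$ and $(k,1)$. Thus $\delta_k[x]=x(k)$ and $\tau_k[x]=0$. We say that $\varphi$ \textit{has colour $j$} if it lies in the range of $S$ and there is $h\in C_j$ with $\|\varphi(k,\cdot)\|_q^q\leq h(k)$ for all $k$. This property passes to $E\varphi$.

\smallskip

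Fix an injection $\sigma$ into $\N$ of the set of tuples $(d,\rho_1,\dots,\rho_i)$, where $d\in\N$, $0\leq i\leq d$, and $\rho_1,\dots,\rho_i$ are arrays with rational entries. We require that $\sigma(d)\geq d$.

\begin{defin}
Let $d\geq2^q$ be an integer and $\rho_1,\dots,\rho_d$ rational arrays. Suppose that the integers $k_i=\sigma(d,\rho_1,\dots,\rho_i)$ satisfy $k_0<k_1<\dots<k_d$. For $1\leq i\leq d$, let $\varphi_i$ be an array of colour $k_{i-1}$, supported in the open interval $(k_{i-1},k_i)$, with $\|\varphi_i-\rho_i\|_1\leq1/d$. Then
\[(2d)^{-1/q}\sum_{i=1}^d(\varphi_i+\tau_{k_i})\]
is called a \textit{special array}, with \textit{pieces} $\varphi_i$ and \textit{cut points} $k_i$.
\end{defin}

Let $W$ be the smallest absolutely convex set of arrays that is stable under restriction to intervals and satisfies:
\begin{enumerate}[(W1)]
\item $\delta_k\in W$ for all $k$;
\item if $\varphi\in W$, $1\leq t\leq\min\supp\varphi$ and $t\|\varphi\|_q\leq1$, then $tS\varphi\in W$;
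\item every special array whose pieces are in $W$ is in $W$.
\end{enumerate}
By minimality, $W$ lies in the unit ball of $\ell_q$. Also by minimality, $W$ is the absolutely convex hull of the arrays in (W1), the arrays in (W2), and the restrictions to intervals of the arrays in (W3).

Let $X$ be the completion of $c_{00}$ for the norm $\|x\|=\sup_{\varphi\in W}|\varphi[x]|$. We have $\|x\|_\infty\leq\|x\|\leq2\|x\|_p$, and the unit vectors form a bimonotone basis of $X$.

\begin{lem}\label{lem:shadow}
Let $E$ be a finite interval.
\begin{enumerate}[\upshape(i)]
\item Every $f\in X^*$ supported in $E$ with $\|f\|<1$ equals $\varphi[\cdot]$ for some $\varphi\in W$ supported in $E$.
\item If $x$ is supported in $E$ and $\|x\|\leq1$, there is an array $\psi$ supported in $E$ with $\|\psi\|_p\leq4$ and $|\varphi[x]-\ip\varphi\psi|\leq5/\min E$ for all $\varphi\in W$.
\end{enumerate}
\end{lem}

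\begin{proof}
Let $W_E$ be the set of elements of $W$ supported in $E$. The functionals $\varphi[\cdot]$, $\varphi\in W_E$, form an absolutely convex set. By the bipolar theorem, it is dense in the unit ball of the finite-dimensional space of functionals supported in $E$. So it contains the open unit ball, which proves (i).

For (ii), let $k=\min E$. Given a nonzero $\varphi\in W_E$, apply (W2) with $t=\min(k,1/\|\varphi\|_q)$. This gives $|\varphi[x]|\leq4/t\leq4\|\varphi\|_q+4/k$. Let $\psi$ range over the ball of radius $4$ of $\ell_p(E\times\{0,1,\dots\})$, which is weakly compact. By the minimax theorem,
\[\min_\psi\sup_{\varphi\in W_E}\big(\varphi[x]-\ip\varphi\psi\big)=\sup_{\varphi\in W_E}\big(\varphi[x]-4\|\varphi\|_q\big)\leq4/k.\]
Truncate a minimizer to a finitely supported one, with an error of at most $1/k$ in $\ell_p$. We conclude by the symmetry of $W$ and its stability under restriction to $E$.
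\end{proof}

\begin{prop}\label{prop:super}
The space $X$ is superreflexive and contains the spaces $\ell_p^n$ uniformly.
\end{prop}

\begin{proof}
Let $b$ be a unit vector of $\ell_q$ supported in $(n,2n]$, and let $t=\|b\|_1\in[1,n]$. Then $\varphi=t^{-1}\sum b(k)\delta_k\in W$, and $tS\varphi\in W$. Hence $\|x\|_p/4\leq\|x\|\leq2\|x\|_p$ for every $x$ supported in $(n,2n]$.

Suppose that $X$ is not superreflexive. Take $\eps>0$ and arbitrarily long systems $(x_i)$ as in Theorem \ref{thm:James}; we may assume that the $x_i$ are finitely supported. Fix $k\geq40/\eps$, and let $P$ be the basis projection onto $[1,k)$. By the pigeonhole principle we can keep arbitrarily long subsystems in which the vectors $Px_i$ are within $\eps/4$ of each other. Let $\psi_i$ be given by Lemma \ref{lem:shadow}(ii) for $x_i-Px_i$. If $\sum a_ix_i$ is the difference of a convex combination of the first vectors and a convex combination of the remaining ones, then
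\[\eps\leq\Big\|\sum a_ix_i\Big\|\leq\frac\eps4+\Big\|\sum a_i\psi_i\Big\|_p+\frac{10}k.\]
So the systems $(\psi_i/4)$ satisfy the condition of Theorem \ref{thm:James} in $\ell_p$, with constant $\eps/8$. This is impossible.
\end{proof}

\section{Operators on subspaces}\label{sec:operators}

The description of operators will follow from the next statement.

\begin{prop}\label{prop:key}
Let $I_1<I_2<\cdots$ be finite intervals. Let $(x_n)$ and $(f_n)$ be bounded sequences in $X$ and $X^*$, with $x_n$ and $f_n$ supported in $I_n$ and $f_n(x_n)\to0$. Then the numbers $\sum a_nb_n$, where $a,b\in c_{00}$, $\|\sum a_nx_n\|\leq2$ and $\|\sum b_nf_n\|\leq1$, are unbounded.
\end{prop}

Fix $(I_n)$, $(x_n)$ and $(f_n)$ as in the statement.

\begin{defin}
A \textit{configuration} $c=(a,b,\varphi,\psi,h)$ consists of $a,b\in c_{00}$, an array $\varphi\in W$ with $\varphi[\cdot]=\sum b_nf_n$, an array $\psi$, and a distribution $h$ such that
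\[\|\varphi(k,\cdot)\|_q^q\leq h(k)\quad\text{and}\quad\|\psi(k,\cdot)\|_p^p\leq h(k)\qquad\text{for all }k.\]
Its \textit{vector} is $y=\sum a_nx_n$, its \textit{value} is $\sum a_nb_n$, and its \textit{error} is
\[\max\Big\{|\varphi[y]|,\ \sup_{\chi\in W}|\chi[y]-\ip\chi\psi|\Big\}.\]
Its \textit{support} is the union of $\supp h$ and of the intervals $I_n$ with $(a_n,b_n)\neq(0,0)$. A number $v>0$ is \textit{attainable} if there is a sequence of configurations of value $v$ whose errors tend to $0$ and whose supports have minima tending to infinity.
\end{defin}

Some number is attainable. Indeed, fix $\theta>0$ with $\theta\|x_n\|\leq1/8$ and $\theta\|f_n\|<1/2$ for all $n$. Apply Lemma \ref{lem:shadow} to $2\theta f_n$ and $8\theta x_n$, and divide the resulting arrays by $2$ and by $8$. We get $\varphi\in W$ and $\psi$, supported in $I_n$, with $\|\varphi\|_q,\|\psi\|_p\leq1/2$. With a suitable $h$ supported in $I_n$, they define a configuration with vector $\theta x_n$ and value $\theta^2$, whose error tends to $0$ with $1/n$.

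The vector of a configuration of error $\eps$ has norm at most $1+\eps$. So Proposition \ref{prop:key} will be proved once we show that $2v$ is attainable whenever $v$ is.

\smallskip

A finite or infinite sequence of configurations $c_n=(a^n,b^n,\varphi_n,\psi_n,h_n)$, with vectors $y_n$, is \textit{rapid} with respect to integers $1\leq k_0<k_1<\cdots$ if each $c_n$ is supported in $(k_{n-1},k_n)$ and has error at most $\eps_n:=2^{-n}/k_{n-1}$. Note that $\sum_{n>m}\eps_n\leq1/k_m$. Given such a sequence, numbers $\gamma_n\in[-1,1]$ and a finite set $F$ of indices, put
\[\Delta_n(\chi)=4\chi[y_n]-\ip\chi{S\psi_n-\gamma_n\tau_{k_n}},\qquad\Delta=\sum_{n\in F}\Delta_n,\qquad M=\sup_{\chi\in W}|\Delta(\chi)|.\]
The number $\Delta_n(\chi)$ depends only on the restriction of $\chi$ to $(k_{n-1},k_n]$.

\begin{lem}\label{lem:basic}
With this notation:
\begin{enumerate}[\upshape(i)]
\item $|\Delta_n(\chi)|\leq8$ for $\chi\in W$, and $|\Delta_n(\chi)|\leq8\|\chi\|_1$ for every array $\chi$;
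\item if $\chi\in W$ has colour $j$, then $|\Delta_n(\chi)|\leq5\alpha_j(h_n)+4\eps_n$;
\item if $C\geq9$ and $|\Delta(\chi)|\leq C+M/2$ for every restriction $\chi$ to an interval of a special array with pieces in $W$, then $M\leq2C$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from $\|y_n\|\leq3/2$ and $\|\psi_n\|_p\leq1$. In particular, $M$ is finite.

In (ii), $\ip\chi{\tau_{k_n}}=0$ because $\chi$ is in the range of $S$. By H\"older's inequality for each fixed $k$, both $|\ip\chi{\psi_n}|$ and $|\ip\chi{S\psi_n}|$ are at most $\alpha_j(h_n)$. Finally, $|\chi[y_n]|\leq|\ip\chi{\psi_n}|+\eps_n$.

For (iii), it suffices to bound $|\Delta|$ by $9$ on the arrays in (W1) and (W2). We have $|\Delta(\delta_k)|\leq8$. Let $\chi=tS\chi'$ be as in (W2). Then
\[|\Delta_n(\chi)|=t\,|\chi'[y_n]-\ip{\chi'}{\psi_n}|\leq t\eps_n.\]
Let $m$ be the first index with $k_m\geq t$; if there is none, $\Delta(\chi)=0$. The indices $n<m$ contribute nothing to $\Delta(\chi)$, the index $m$ contributes at most $8$, and the others contribute at most $t/k_m\leq1$ in total.
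\end{proof}

Given an infinite rapid sequence of configurations of value $v$, and an admissible set $F$ with $|F|=N$, define the \textit{average} $c_F$ to be
\[\Big(\frac4{N^{1/p}}\sum_{n\in F}a^n,\ \ \frac1{4N^{1/q}}\sum_{n\in F}b^n,\ \ \frac1{N^{1/q}}\sum_{n\in F}S\varphi_n,\ \ \frac1{N^{1/p}}\sum_{n\in F}S\psi_n,\ \ h_F\Big).\]
Its third component is in $W$, by (W2) applied to $N^{-1}\sum\varphi_n$ with $t=N^{1/p}$. So $c_F$ is a configuration, and its value is again $v$.

\begin{lem}\label{lem:average}
Every sequence witnessing that $v$ is attainable has a rapid subsequence for which $c_F$ has error at most $66\,|F|^{-1/p}$, for all admissible $F$.
\end{lem}

\begin{proof}
If $j=\sigma(d,\rho_1,\dots,\rho_i)$, put $d(j)=d$ and $P(j)=\{\sigma(d,\rho_1,\dots,\rho_u):0\leq u\leq i\}$. For a distribution $h$ and $k\in\N$, let $P(h,k)$ be the union of the sets $P(j)$ over all $j$ in the range of $\sigma$ with $d(j)\leq k$ and $\alpha_j(h)>k^{-2}$. By Lemma \ref{lem:few}, $|P(h,k)|$ is bounded by a function of $k$. Passing to a subsequence, we may assume that for each $k$, the sets $P(h_n,k)$ converge pointwise to a finite set $P_\infty(k)$.

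We extract a further subsequence inductively, starting with $k_0=1$. Given $k_0,\dots,k_{n-1}$, choose $c_n$ supported after $k_{n-1}$, with error at most $\eps_n$, and such that $P(h_n,k_m)\cap[1,k_{n-1}]\subseteq P_\infty(k_m)$ for all $m<n$. Then choose $k_n$ beyond the support of $c_n$ and beyond $P_\infty(k_{n-1})$. This yields a rapid sequence with
\begin{equation}\label{eq:markers}
P(h_n,k_m)\cap(k_{m+1},k_{n-1}]=\varnothing\qquad\text{for all }m,n.
\end{equation}

Let $F$ be admissible, and take all $\gamma_n=0$, so that $\Delta$ vanishes on every $\tau_k$. We claim that $M\leq66$. Let $\chi$ be the restriction to an interval $E$ of a special array with pieces $\chi_1,\dots,\chi_d\in W$ and cut points $l_0<\dots<l_d$. Let $m$ be the least integer with $m\geq\min F$ and $k_m\geq d$. Then $|F|\leq k_m$. Since $l_0\geq d$, the indices $n\in F$ with $n<m$ contribute nothing below.

If $l_d\leq k_{m+1}$, then $|\Delta(\chi)|\leq16$. Otherwise let $i\geq1$ be least with $l_i>k_{m+1}$. Split $\chi$ into its restrictions to $[1,l_{i-1}]$, to $(l_{i-1},l_i]$ and to $(l_i,\infty)$; all three are in $W$. The first is supported in $[1,k_{m+1}]$ and contributes at most $16$ to $|\Delta(\chi)|$. The second contributes $(2d)^{-1/q}|\Delta(E\chi_i)|\leq M/2$.

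For the third, let $s>m+1$ satisfy $k_{s-1}<l_i\leq k_s$. The indices $n<s$ contribute nothing, and $n=s$ contributes at most $8$. Let $n>s$ and $u>i$. The piece $\chi_u$ has colour $j=l_{u-1}$, with $d(j)\leq k_m$ and $l_i\in P(j)\cap(k_{m+1},k_{n-1}]$. So $\alpha_j(h_n)\leq k_m^{-2}$ by \eqref{eq:markers}. By Lemma \ref{lem:basic}(ii), these pairs $(n,u)$ contribute at most $d(5|F|k_m^{-2}+4/k_m)\leq9$.

Altogether $|\Delta(\chi)|\leq33+M/2$, and the claim follows from Lemma \ref{lem:basic}(iii). Let $\varphi$, $\psi$ and $y$ be the arrays and the vector of $c_F$. Then $\chi[y]-\ip\chi\psi=|F|^{-1/p}\Delta(\chi)$ for every $\chi$, and $|\varphi[y]|\leq|F|^{-1}\sum\eps_n\leq|F|^{-1}$. This gives the required bound.
\end{proof}

\begin{lem}\label{lem:coloured}
If $v$ is attainable, then for every $j$ there is a configuration $(a,b,\varphi,\psi,h)$ of value $v$ and error at most $4^{-j}$, supported after $j$, such that $h\in C_j$ and $\varphi$ has colour $j$.
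\end{lem}

\begin{proof}
Take a sequence given by Lemma \ref{lem:average}, and let $(F_k)$ be given by Proposition \ref{prop:colours}(ii) for its distributions. The averages $c_{F_k}$ again witness that $v$ is attainable. Apply Lemma \ref{lem:average} to them, and average over an admissible set of cardinality $n_j$ lying far enough out. The resulting distribution is in $C_j$, the resulting $\varphi$ is in the range of $S$, and the error is at most $66\,n_j^{-1/p}\leq4^{-j}$.
\end{proof}

The next lemma completes the proof of Proposition \ref{prop:key}.

\begin{lem}\label{lem:double}
If $v$ is attainable, then so is $2v$.
\end{lem}

\begin{proof}
Fix an integer $d\geq2^q$ and put $k_0=\sigma(d)$. For $n=1,\dots,d$ in turn, let $c_n$ be given by Lemma \ref{lem:coloured} with $j=k_{n-1}$. Then choose a rational array $\rho_n$ with $\|\varphi_n-\rho_n\|_1\leq1/d$ such that $k_n=\sigma(d,\rho_1,\dots,\rho_n)$ lies beyond the support of $c_n$. This is possible because there are infinitely many candidates and $\sigma$ is injective. As $k_{n-1}\geq n$, the sequence $c_1,\dots,c_d$ is rapid.

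Take $F=\{1,\dots,d\}$ and $\gamma_n=\ip{\varphi_n}{S\psi_n}$. With this choice,
\begin{equation}\label{eq:cancel}
|\Delta_n(\varphi_n+\tau_{k_n})|=4|\varphi_n[y_n]|\leq4\eps_n.
\end{equation}
We claim that $M\leq106$. Let $\chi$ be the restriction to an interval $E$ of a special array with pieces $\chi_1,\dots,\chi_{d'}\in W$ and cut points $l_0<\dots<l_{d'}$. Call the restriction of $\chi$ to $(l_{u-1},l_u]$ its $u$-th block; it belongs to $W$. Let $r$ be the largest index with $l_r\in\{k_0,\dots,k_d\}$, and $r=0$ if there is none.

If $r\geq1$, the injectivity of $\sigma$ gives $d'=d$, $l_u=k_u$ for $0\leq u\leq r$, and $\|\chi_u-\varphi_u\|_1\leq2/d$ for $1\leq u\leq r$. For the latter $u$, \eqref{eq:cancel} and Lemma \ref{lem:basic}(i) yield
\[|\Delta(\chi_u+\tau_{l_u})|=|\Delta_u(\chi_u+\tau_{k_u})|\leq4\eps_u+16/d.\]
At most two blocks are cut by $E$, and a cut block with $u\leq r$ contributes at most $8$. So the first $r$ blocks contribute at most $4+16+16=36$ to $|\Delta(\chi)|$.

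For $u>r$ we have $\Delta(\tau_{l_u})=0$, and the blocks with $l_u\leq k_0$ contribute nothing. Let $i>r$ be least with $l_i>k_0$; if there is no such index, then $|\Delta(\chi)|\leq36$. The $i$-th block contributes at most $(2d')^{-1/q}M\leq M/2$.

It remains to consider the restriction of $\chi$ to $(l_i,\infty)$. Let $D=\max(d,d')$. For $u>i$, the colour $l_{u-1}$ of $\chi_u$ is at least $D$ and differs from all the $k_n$. The indices $n$ with $k_n<d'$ contribute nothing, and the first other index contributes at most $8$. For each later $n$, we have $h_n\in C_{k_{n-1}}$ with $k_{n-1}\geq D$, so $\alpha_{l_{u-1}}(h_n)\leq D^{-2}$ by Proposition \ref{prop:colours}(i). By Lemma \ref{lem:basic}(ii), these indices contribute at most $d'(5dD^{-2}+4/D)\leq9$.

Thus $|\Delta(\chi)|\leq53+M/2$, which proves the claim. Now put
\begin{gather*}
a=4(2d)^{-1/p}\sum a^n,\qquad b=(2d)^{-1/q}\sum b^n,\qquad h=(2d)^{-1}\sum(h_n+1_{\{k_n\}}),\\
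\varphi=(2d)^{-1/q}\sum(\varphi_n+\tau_{k_n}),\qquad\psi=(2d)^{-1/p}\sum(S\psi_n-\gamma_n\tau_{k_n}).
\end{gather*}
The array $\varphi$ is special, so $(a,b,\varphi,\psi,h)$ is a configuration. It is supported after $d$, and its value is $4(2d)^{-1}dv=2v$. Its vector $y$ satisfies $|\varphi[y]|\leq2/d$ and $\chi[y]-\ip\chi\psi=(2d)^{-1/p}\Delta(\chi)$ for every $\chi$. So its error is at most $106\,d^{-1/p}$. As $d$ is arbitrarily large, $2v$ is attainable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}]
In view of Proposition \ref{prop:super}, only the statement about operators remains. Let $Y$ be a subspace of $X$ and $T\colon Y\to X$ an operator. We first show that, for weakly null sequences $(y_n)$ in $Y$ and $(g_n)$ in $X^*$,
\begin{equation}\label{eq:null}
g_n(y_n)\to0\quad\Longrightarrow\quad g_n(Ty_n)\to0.
\end{equation}
Otherwise, after passing to a subsequence and rescaling, $g_n(Ty_n)=1$ for all $n$. The basis of the reflexive space $X$ is shrinking. So, after a further extraction, there are finite intervals $I_1<I_2<\cdots$ such that the restrictions $x_n$ and $f_n$ of $y_n$ and $g_n$ to $I_n$ are seminormalized and
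\[\sum_n\big(\|y_n-x_n\|+\|g_n-f_n\|\big)+\sum_{m\neq n}|g_m(Ty_n)|<\infty.\]
In particular $f_n(x_n)\to0$. Let $a,b$ be as in Proposition \ref{prop:key}. By bimonotonicity, $\|a\|_\infty$ and $\|b\|_\infty$ are bounded by a constant independent of $a$ and $b$. Hence so are the norms of $y=\sum a_ny_n$ and $g=\sum b_ng_n$, and the difference $g(Ty)-\sum a_nb_n$. Since $\sum a_nb_n$ is unbounded, this contradicts the boundedness of $T$.

By Lemma \ref{lem:biorth}, there are weakly null sequences $(v_k)$ in $Y$ and $(w_k)$ in $X^*$ with $w_k(v_k)=1$. We may assume that $w_k(Tv_k)\to\lambda$. Suppose that $K=T-\lambda\incl_{Y,X}$ is not compact. By reflexivity and Lemma \ref{lem:biorth}, there are weakly null sequences $(y_n)$ in $Y$ and $(g_n)$ in $X^*$ with $g_n(Ky_n)=1$. We may assume that $g_n(y_n)\to c$. Put $y_n'=y_n+v_{k_n}$ and $g_n'=g_n-cw_{k_n}$, where $k_n$ increases fast enough. Then $g_n'(y_n')\to0$ and $g_n'(Ky_n')\to1$, so $g_n'(Ty_n')\to1$. This contradicts \eqref{eq:null}.
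\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the space $X$ of Theorem \ref{thm:space} for some $p\neq2$. It is HI, since the projection of a direct sum of two subspaces onto one of them is not a compact perturbation of a multiple of the inclusion. By Theorem \ref{thm:Szankowski}, $X$ has a subspace $Y$ without the CAP. This subspace is separable, superreflexive and HI, and it has the scalar-plus-compact property. By Theorems \ref{thm:generic} and \ref{thm:Enflo}, it has an equivalent uniformly convex and uniformly smooth norm for which every operator attains its norm.

For the complex case, consider the complexification $Y\oplus iY$, which is separable and superreflexive. Its complex-linear operators have the form $T_1+iT_2$ with $T_1,T_2\in\cL(Y)$, so it has the scalar-plus-compact property over $\C$. It fails the CAP, because $Y$ is complemented in it as a real space. Theorems \ref{thm:generic} and \ref{thm:Enflo} apply again.
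\end{proof}

\begin{rem}
For the norms obtained in section \ref{sec:generic}, attainment holds in a strong form. If $\|T\|>|\lambda(T)|$, every maximizing sequence for $T$ has a convergent subsequence. If $\|T\|=|\lambda(T)|$, then $\lambda(T)$ is an eigenvalue of $T$.

As recalled in the introduction, a space can be renormed as in Question \ref{q:main} only if its algebra of operators is reflexive. We do not know whether this necessary condition is also sufficient.
\end{rem}

\end{document}
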